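# Universal finite type invariants of all closed 3-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Garoufalidis and Ohtsuki mapped trivalent graphs, modulo AS and IHX, onto the graded space of Ohtsuki's filtration of homology spheres. Le proved that their map is an isomorphism. We determine the rational graded space for every closed oriented 3-manifold and construct a universal finite type invariant. For positive first Betti number there is exactly one further family of relations, and it depends on the triple cup product. We also solve the same problem for the Goussarov–Habiro filtration, by proving that Garoufalidis's brane relation is complete.

## 1. Introduction

All 3-manifolds are compact, connected and oriented. All vector spaces are over $\mathbb Q$.

### 1.1. Two filtrations

A framed link is *admissible* if its components are null-homologous, its linking numbers vanish, and its framings are $\pm1$. If $L\subset X$ is an admissible link, or a disjoint union of Y-graphs [GGP, H], put
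$$[X,L]=\sum_{S\subset L}(-1)^{|S|}X_S,$$
where $X_S$ is the result of surgery on the set $S$ of components. Both kinds of surgery are reversible, and both identify the first homology groups canonically.

Fix a closed manifold $M$. A *marked manifold* is a closed manifold $M'$ with an isomorphism $H_1(M';\mathbb Z)\cong H_1(M;\mathbb Z)$, up to diffeomorphisms preserving orientation and marking.

Let $\mathcal S^O(M)$ be the set of marked manifolds obtained from $M$ by sequences of admissible surgeries. Let $F^O_m(M)\subset\mathbb Q\mathcal S^O(M)$ be spanned by the brackets of $m$-component admissible links, and put $\operatorname{gr}^O_m=F^O_m/F^O_{m+1}$. This is Ohtsuki's filtration, as extended by Cochran and Melvin [CM]. Using Y-graphs instead gives the Goussarov–Habiro objects $\mathcal S^Y$, $F^Y_n$ and $\operatorname{gr}^Y_n$.

An invariant has *type $m$* if it kills $F_{m+1}$. We use the same notation for manifolds with parametrized boundary, without markings. Unmarked closed manifolds are treated in Corollary 7.1.

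### 1.2. Diagrams

Let $\mathcal A(V)$ be spanned by vertex-oriented uni-trivalent graphs whose legs are labelled by a vector space $V$, modulo AS, IHX and multilinearity. Every component must contain a trivalent vertex. The product is disjoint union, and a hat denotes completion.

The *degree* of a diagram is its number of trivalent vertices, and $\mathcal A_n$ denotes the part of degree $n$. The *weight* is the number of internal edges, that is, edges with no univalent end. A *tripod* is a component with one trivalent vertex and three legs, so $\mathcal A_1(V)=\Lambda^3V$.

Let $\mathcal A'(V)$ be spanned by the diagrams without tripods, and let $\mathcal A'_{(m)}(V)$ be its part of weight $m$. On $\mathcal A'$ we have $\frac12\deg\le\operatorname{wt}\le\frac32\deg$.

A *rooted* diagram $D$ has one unlabelled leg, its root. It is *reduced* if no component other than that of the root is a tripod. For $v\in V$ and $\xi\in V^*$ we use three operations.

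* $D[v]$ is $D$ with its root labelled $v$.
* $\partial_\xi D=\sum_\ell\xi(v_\ell)\cdot(D\text{ with the root glued to }\ell)$. The sum is over the labelled legs $\ell$, and $v_\ell$ is the label of $\ell$.
* For an unrooted diagram $P$, $d_\xi P=\sum_\ell\xi(v_\ell)\cdot(P\text{ with }\ell\text{ made the root})$.

For $\mu\in\Lambda^3V$ put
$$\partial^\mu_\xi D=e^{-\mu}\partial_\xi(De^\mu)=\partial_\xi D+D\smile d_\xi\mu,$$
where $\smile$ glues the two roots. If $D$ is reduced of weight $m-1$, then $\partial_\xi^\mu D\in\mathcal A'_{(m)}$. Define
$$\mathcal B^O_m(V,\mu)=\frac{\mathcal A'_{(m)}(V)}{\langle\partial^\mu_\xi D:\ D\text{ reduced}\rangle},\qquad \mathcal B^Y_n(V)=\frac{\mathcal A_n(V)}{\langle\partial_\xi D\rangle}.$$

### 1.3. The result

Let $H=H_1(M;\mathbb Q)$, and let $\mu\in\Lambda^3H$ be the triple cup product form of $M$. Its overall sign convention is fixed in Lemma 3.3. The sign is immaterial, since multiplication by $(-1)^{\deg}$ interchanges the relations for $\mu$ and $-\mu$.

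**Main Theorem.** For every closed 3-manifold $M$ there are invariants
$$Z^O:\mathcal S^O(M)\to\prod_m\mathcal B^O_m(H,\mu),\qquad Z^Y:\mathcal S^Y(M)\to\prod_n\mathcal B^Y_n(H).$$
They are equivariant under changes of marking, preserve the filtrations, and induce isomorphisms
$$\textbf{(O)}\quad \operatorname{gr}^O_m(M)\cong\mathcal B^O_m(H,\mu),\qquad\qquad \textbf{(Y)}\quad\operatorname{gr}^Y_n(M)\cong\mathcal B^Y_n(H)$$
for all $m,n\ge0$. Hence, in either theory, every rational invariant of type $m$ is a unique linear function of $Z_{\le m}$.

### 1.4. Previous results and what is new

* For $M=S^3$, $\mathcal B^O_m$ is the space of trivalent graphs with $m$ edges. The main theorem of [GO] is a surjection $\mathcal B^O_m\to\operatorname{gr}^O_m(S^3)$. Le [Le] proved injectivity using the LMO invariant. For homology spheres the two filtrations agree after reindexing [GGP].
* Statement (Y) is known for rational homology spheres [G]; see also [Mo]. Its analogue for Lagrangian cobordisms, including homology cylinders, is due to Cheptea, Habiro and Massuyeau [CHM].
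* For general $M$, Garoufalidis [G] found the *brane relation* $\partial_\xi D=0$ and a surjection from $\mathcal B^Y_n(H)$ onto the graded space. He left the lower bound open when $b_1>0$.
* Cochran and Melvin [CM] proved that their graded groups are finitely generated and are quotients of diagram groups. They showed that AS and IHX do not give all the relations.

The LMO invariant cannot supply the missing lower bounds, since it is trivial for $b_1>3$ (see [CM, §1]).

**The new results** are both isomorphisms and both universal invariants for every $M$ with $b_1(M)>0$, including the twisted relation $\partial^\mu_\xi D=0$. We make no claim about torsion in the integral theories.

The construction extends the Århus integral [Å] to degenerate linking matrices. It is motivated by perturbative Chern–Simons theory, where the effective action on cohomology is defined up to canonical transformations [CaM]. For $b_1=1$, compare also Lescop's two-loop invariant [Les].

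## 2. Results that we use

### 2.1. Wick contraction

For a symmetric bilinear form $g$ on $V$, let $\Delta_g$ glue an unordered pair of legs $\ell,\ell'$ in all possible ways, with coefficient $g(v_\ell,v_{\ell'})$. Then $W_g=e^{-\Delta_g}$ is the sum over partial matchings of the legs, with a factor $-g$ for each glued pair.

This operator preserves degree and is the identity in degree one. Also $W_g-1$ raises weight, and $W_gW_h=W_{g+h}$. By the usual exponential formula, $W_g$ preserves *group-like* series, meaning exponentials of series of connected diagrams.

### 2.2. The Kontsevich–LMO invariant

A *based link* is an ordered, oriented, framed link $T$ whose components are joined by disjoint bands to a fixed ball. It determines a bottom tangle in the complement of the ball.

Let $T$ lie in an integral homology sphere $N$. Let $V_T=H_1(N\setminus T;\mathbb Q)$, with the meridians $x_i$ as basis. We view the linking matrix as a map $Q:V_T^*\to V_T$. Thus $Qx_i^*$ is the class of the $i$-th framed longitude, and $\operatorname{coker}Q=H_1(N_T;\mathbb Q)$.

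Take the Kontsevich–LMO invariant of the bottom tangle [Å; CHM, §3]. Bracket the two ends of each strand together, and bracket these pairs from the left. Normalize each strand as a surgery component, that is, use the normalization $\check Z$. Apply the inverse PBW map and remove the exponential of struts. This gives an invariant $\zeta(N,T)\in\hat{\mathcal A}(V_T)$ with the following standard properties.

**(Z1)** $\zeta(N,T)$ is group-like.

**(Z2)** Deleting the $i$-th component sets $x_i=0$.

**(Z3)** Suppose $T=T'\cup K$ and $Q=\begin{pmatrix}A&B\\B^t&\Lambda\end{pmatrix}$, where the linking matrix $\Lambda$ of $K$ is unimodular. Put $p=(1,-B\Lambda^{-1}):V_T\to V_{T'}$ and $h=0\oplus\Lambda^{-1}$. Then
$$\zeta(N_K,T')=u^{-\sigma(\Lambda)}\,p_*W_h\,\zeta(N,T).$$
Here $u^{-\sigma}=u_+^{-\sigma_+}u_-^{-\sigma_-}$, where $\sigma_\pm$ count the positive and negative eigenvalues. The $u_\pm$ are fixed legless series of the form $1+(\text{degree}\ge2)$. The map $p$ is the natural map on homology.

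**(Z4)** For $N=S^3$, the degree-one part $\zeta_1$ does not depend on the framings. For three components with zero linking numbers it equals $\bar\mu_{123}\,x_1\wedge x_2\wedge x_3$, up to a universal sign, where $\bar\mu_{123}$ is Milnor's invariant [HaM].

For $N=S^3$, (Z3) is the Gaussian integral that defines the invariant. The general case follows by iterated integration [Å, II, §2.4].

### 2.3. Claspers and homology cylinders

A leaf of a Y-graph is *trivial* if it bounds a disc that induces its framing and has interior disjoint from all the Y-graphs. Surgery on a Y-graph with a trivial leaf does not change the manifold. The diffeomorphism is supported near the graph and the disc [GGP, H], so it respects markings.

The relation of *$Y_k$-equivalence* is generated by surgery on tree claspers with $k$ vertices. Such a clasper consists of $k$ Y-graphs, with a small 0-framed Hopf pair of leaves for each of its $k-1$ internal edges.

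Let $\Sigma$ be a surface of genus $r/2$ with one boundary component. Let $\mathcal C$ be the monoid of homology cylinders over $\Sigma$. These are the manifolds $X$ with boundary $\partial(\Sigma\times I)$ for which $H_1(\partial X;\mathbb Z)\to H_1(X;\mathbb Z)$ is onto, with the same kernel as for $\Sigma\times I$. We use the following facts [H; CHM; HM, §§1–2].

**(H1)** $\mathcal C$ is a single $Y_1$-equivalence class, and $\dim\operatorname{gr}^Y_n(\mathcal C)=\dim\mathcal A_n(\mathbb Q^r)$.

**(H2)** $\mathcal C/Y_k$ is a finitely generated nilpotent group. The truncated LMO homomorphism $z$ maps it to the rational points of a unipotent algebraic group. The coordinates of $z$ have finite Y-type. The kernel of $z$ is torsion, because $z$ is rationally injective on each quotient $Y_j\mathcal C/Y_{j+1}$ with $j<k$.

Finally, we use Malcev's theorem [R, Ch. II]: a finite-dimensional unipotent representation of a finitely generated group of unitriangular rational matrices extends to an algebraic representation of its Zariski closure.

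## 3. Construction of the invariants

Present $M$ as $N_T$, where $T$ is a based link in a homology sphere $N$. Write $V=V_T$, and let $\pi:V\to H$ be the projection. It identifies $H^*$ with $\ker Q$.

A *propagator* is a symmetric form $g$ on $V$ with $QgQ=Q$. This condition prescribes $g$ on $\operatorname{im}Q$ and nowhere else, so propagators exist. Put
$$P_g=\pi_*W_g\,\zeta(N,T),\qquad\mu_T=\pi_*\zeta_1(N,T).$$
The series $P_g$ is group-like with degree-one part $\mu_T$. Hence $e^{-\mu_T}P_g$ has no tripods. Define
$$Z^Y=[\,u^{-\sigma(Q)}P_g\,]\in\hat{\mathcal B}^Y(H),\qquad Z^O=[\,u^{-\sigma(Q)}e^{-\mu_T}P_g\,]\in\hat{\mathcal B}^O(H,\mu_T).\tag{1}$$

**Lemma 3.1.** These classes do not depend on $g$.

*Proof.* The difference $k$ of two propagators vanishes on $\operatorname{im}Q\times\operatorname{im}Q$. Therefore $k=\sum_j(\xi_j\otimes\eta_j+\eta_j\otimes\xi_j)$ with $\xi_j\in H^*$ and $\eta_j\in V^*$. It follows that $\Delta_k=\sum_j\partial_{\xi_j}d_{\eta_j}$.

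Write $W_{g+tk}\zeta=e^{S_t}$ with $S_t$ connected. In each degree this is polynomial in $t$, and
$$\frac d{dt}P_{g+tk}=-\sum_j\partial_{\xi_j}(D_je^{\mu_T})=-e^{\mu_T}\sum_j\partial_{\xi_j}^{\mu_T}D_j,$$
where
$$D_j=\pi_*(d_{\eta_j}S_t)\cdot e^{-\mu_T}P_{g+tk}.$$
Each $D_j$ is a series of reduced diagrams. Integrate from $0$ to $1$, and note that multiplication by legless diagrams preserves both spaces of relations. ∎

**Proposition 3.2.** The elements $\mu_T$, $Z^Y$ and $Z^O$ do not depend on the presentation, including the choice of diffeomorphism $N_T\cong M$.

*Proof.* First compare $(N,T'\cup K)$ with $(N_K,T')$, in the notation of (Z3). The linking matrix of the latter is $Q'=A-B\Lambda^{-1}B^t$, and $\sigma_\pm(Q)=\sigma_\pm(Q')+\sigma_\pm(\Lambda)$. Direct multiplication gives
$$pQ=(Q',0),\qquad QhQ=Q-(Q'\oplus0).$$
So if $g'$ is a propagator for $Q'$, then $g=p^tg'p+h$ is a propagator for $Q$. Moreover $W_{g'}p_*W_h=p_*W_g$. By (Z3) and Lemma 3.1, the two presentations give the same elements.

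Now take any two presentations $(N_1,T_1)$ and $(N_2,T_2)$ of $M$. Each determines in $M$ a ball joined by bands to the surgery solid tori. After an isotopy, the balls coincide and the two systems of bands and solid tori are disjoint, with the second set of bands attached after the first.

Undo both surgeries. This gives a closed manifold containing a based link $T_1\cup T_2$. Present that manifold by surgery on a link $T_3\subset S^3$. By general position, $T_1\cup T_2$, with its ball and bands, lies in $S^3\setminus T_3$. Choose bands for $T_3$.

In $(S^3,T_1\cup T_2\cup T_3)$, surgery on $T_2\cup T_3$ gives $(N_1,T_1)$, and surgery on $T_1\cup T_3$ gives $(N_2,T_2)$. These identifications are compatible with those with $M$. Both sublinks are unimodular, since the $N_i$ are homology spheres. Apply the first paragraph twice. ∎

In particular the three elements are natural under diffeomorphisms. Transporting them by the marking gives equivariant invariants of marked manifolds.

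**Lemma 3.3.** Up to a universal sign, $\mu_T$ is the triple cup product form.

*Proof.* Adding split unknots with nonzero framings does not change the rational cup product form. It does not change $\mu_T$ either, by (Z2), since $\pi$ kills the new meridians. After such additions, handle slides make the linking matrix diagonal (the diagonalization lemma of [O], applied to the nondegenerate part of $Q$).

Both forms are then given by the triple Milnor invariants of the 0-framed components. For $\mu_T$ this follows from (Z2) and (Z4). For the cup product it is Turaev's formula [CM, Lemma 4.2]. ∎

We choose the sign convention so that $\mu=\mu_T$.

## 4. The exterior of a surgery link

Fix a presentation $M=S^3_T$ with a positive even number $r$ of components. Keep the notation $V$, $Q$, $\pi$. Let $U$ be a regular neighbourhood of the ball, the bands and $T$, and let $E$ be its exterior. Surgery on $T$ turns $U$ into a handlebody $U_T$, whose meridian discs are bounded by the framed longitudes of $T$.

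The map $H_1(\partial E;\mathbb Z)\to H_1(E;\mathbb Z)$ is onto, and its kernel is a Lagrangian direct summand. The mapping class group acts transitively on such summands. We may therefore parametrize $\partial E$ so that $E\in\mathcal C$. Then
$$\mathcal S^O(E)\subset\mathcal S^Y(E)=\mathcal C.$$

For $X\in\mathcal C$, the manifold $X\cup U$ is a homology sphere in which $T$ has linking matrix $Q$. Put
$$\zeta(X)=\zeta(X\cup U,T),\qquad\Phi(X)=X\cup U_T,$$
and mark $\Phi(X)$ by means of the $x_i$. Formula (1) computes the invariants of $\Phi(X)$ from $\zeta(X)$.

**Lemma 4.1.** In both theories, $\Phi$ maps $\mathcal S(E)$ onto $\mathcal S(M)$ and $F_m(E)$ onto $F_m(M)$.

*Proof.* Clearly $\Phi$ takes brackets to brackets. Conversely, links and Y-graphs in $\Phi(X)$ can be isotoped off $U_T$, which is a neighbourhood of a graph.

The kernel of $H_1(X;\mathbb Z)\to H_1(\Phi(X);\mathbb Z)$ is generated by the boundaries of the meridian discs of $U_T$. By sliding over these discs, we can make each component of an admissible link null-homologous in $X$. Linking numbers and framings can then be computed from Seifert surfaces in $X$, so the link is admissible in $X$.

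Thus every surgery and every bracket in $\Phi(X)$ lifts to $X$. Induct on the length of a sequence of surgeries. ∎

## 5. Proof of (Y)

Let $G$ consist of $n$ disjoint Y-graphs in the exterior of a based link $T$. Orient the leaves, and let $v_\ell\in V_T$ be the class of the leaf $\ell$. Take $n$ tripods whose legs correspond to the leaves. Let $\langle G\rangle$ be the sum over partial matchings of these legs, where a glued pair contributes $\operatorname{lk}(\ell,\ell')$ and an unmatched leg is labelled $v_\ell$.

The next formula is of a well-known kind. Its proof follows the counting argument of [G].

**Lemma 5.1.** For any based link in a homology sphere $N$, the series $\zeta([(N,T),G])$ has no terms of degree less than $n$. If $N=S^3$, its degree-$n$ part is $\pm\langle G\rangle$. A half twist in one edge of $G$ reverses the sign.

*Proof.* Surgery on a Y-graph is surgery on its three leaves $a_\ell$ and on 0-framed Borromean rings $b_\ell$. The rings lie in a ball disjoint from $T$ and from the other graphs. The ring $b_\ell$ links $a_\ell$ once, and has zero linking number with every other component.

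Call $(a_\ell,b_\ell)$ an *arm*. Surgery on a proper subset of the three arms of a Y-graph has no effect. So the bracket equals the alternating sum over all subsets $S$ of the $3n$ arms.

The linking matrix of $S$ has the form $\begin{pmatrix}\lambda&1\\1&0\end{pmatrix}$, so $\sigma_\pm=|S|$. Denoting meridians by the names of their components, the data in (Z3) are
$$h(a_\ell,a_{\ell'})=0,\quad h(a_\ell,b_{\ell'})=\delta_{\ell\ell'},\quad h(b_\ell,b_{\ell'})=-\lambda_{\ell\ell'},\quad p(a_\ell)=0,\quad p(b_\ell)=-v_\ell.$$
These formulas do not depend on $S$.

Put $\kappa=(u_+u_-)^{-1}$, and expand $\zeta$ of the union of $T$ and all the arms in the meridian basis. By (Z2) and (Z3), a diagram $P$ with labels from exactly $k$ arms contributes
$$(-\kappa)^k(1-\kappa)^{3n-k}\,p_*W_hP.$$
This has degree at least $k/3+2(3n-k)\ge n$. Equality requires $P$ to be a product of $n$ tripods with exactly one leg on each arm.

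In that case a leg labelled $a_\ell$ has no partner under $h$ and is killed by $p$. So only the labels $b_\ell$ contribute. By (Z2) and (Z4), the tripods in $\zeta_1$ with only such labels are those of the $n$ Borromean triples, each with coefficient $\pm1$. A half twist reverses this coefficient. Using (Z1) and applying $p_*W_h$ gives $\pm\langle G\rangle$. ∎

Given a diagram $D$ of degree $n$ with labels among the $x_i$, place $n$ Y-graphs in $E$, one for each vertex. Use a small Hopf pair of leaves for each internal edge, and a meridian of $T_i$ for each leg labelled $x_i$. Then $\langle G\rangle=\pm D$. So $\zeta$ induces a surjection
$$\operatorname{gr}^Y_n(E)\longrightarrow\mathcal A_n(V).\tag{2}$$
By (H1) it is an isomorphism. Composing its inverse with $\Phi$ gives a surjection $\psi:\mathcal A_n(V)\to\operatorname{gr}^Y_n(M)$.

By Lemmas 4.1 and 5.1, $Z^Y$ preserves the filtration, and
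$$(\operatorname{gr}Z^Y)\circ\psi=[\pi_*W_g(\,\cdot\,)].\tag{3}$$

We now derive the brane relation of [G] in the marked setting. Realize a rooted diagram $D$ as above. For the root leaf use a framed longitude of $T_i$, closer to $T_i$ than the rest of $G$. Then $\langle G\rangle=\pm(D[Qx_i^*]+\partial_{x_i^*}D)$. In $M$ this leaf is trivial, so $[M,G]=0$. By linearity,
$$\psi\big(D[Q\xi]+\partial_\xi D\big)=0\qquad(\xi\in V^*).\tag{4}$$

Choose a section $s:H\to V$ of $\pi$, so that $V=sH\oplus\operatorname{im}Q$. Relation (4) replaces a diagram having a label in $\operatorname{im}Q$ by diagrams with two fewer legs. By induction, $\psi s_*:\mathcal A_n(H)\to\operatorname{gr}^Y_n(M)$ is onto. Taking $\xi\in\ker Q$ in (4) shows that it factors through $\mathcal B^Y_n(H)$.

Finally, choose the propagator with $g(sH,V)=0$. By (3), the composite
$$\mathcal B^Y_n(H)\twoheadrightarrow\operatorname{gr}^Y_n(M)\xrightarrow{\ \operatorname{gr}Z^Y\ }\mathcal B^Y_n(H)$$
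is the identity. Both maps are therefore isomorphisms. ∎

## 6. Proof of (O)

### 6.1. Leading terms

Let $y_1,\dots,y_m$ be the basis of $\mathbb Q^m$, and put
$$R_V=\ker\big(\Lambda^3(V\oplus\mathbb Q^m)\to\Lambda^3V\big).$$
Define a linear map $c$ on diagrams whose labels lie in $V$ or among the $y_i$. If each $y_i$ occurs exactly twice, $c$ glues these $m$ pairs. Otherwise $c$ is zero. Then $\rho\mapsto c(e^\rho)$ is a polynomial map $R_V\to\mathcal A'_{(m)}(V)$.

Let $L$ be an admissible link in $X\in\mathcal C$, with meridians $y_1,\dots,y_m$ and framings $\epsilon_i$. Choose bands for it. By (Z2),
$$\zeta_1(X\cup U,T\cup L)=\tau+\rho(L),\qquad\text{where }\tau=\zeta_1(X)\text{ and }\rho(L)\in R_V.$$

**Lemma 6.1.** $\zeta([X,L])=\epsilon_1\cdots\epsilon_m\,e^\tau c(e^{\rho(L)})+(\text{weight}>m)$.

*Proof.* The linking matrix of $T\cup L$ is $Q\oplus\operatorname{diag}(\epsilon_i)$. Let $o_i$ set $y_i=0$. Let $J_i$ sum over the perfect matchings of the $y_i$-legs, with a factor $-\epsilon_i$ for each pair. By (Z2) and (Z3),
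$$\zeta([X,L])=\prod_i\big(o_i-u_{\epsilon_i}^{-1}J_i\big)\,\zeta(X\cup U,T\cup L).$$
Consider the effect of the $i$-th factor on a diagram with $k$ legs labelled $y_i$.

* If $k=0$, it multiplies by $1-u_{\epsilon_i}^{-1}$, which raises weight by at least three.
* If $k$ is odd, it gives zero.
* If $k\ge4$, it raises weight by at least two.
* If $k=2$, it is $\epsilon_i$ times the gluing of the two legs, plus terms of higher weight.

The weight-zero part of $\zeta(X\cup U,T\cup L)$ is $e^{\tau+\rho(L)}$, and the lemma follows. ∎

Taking $m=1$ shows that $\tau$ is constant on $\mathcal S^O(E)$. Hence $\mu=\pi_*\tau$ is constant on $\mathcal S^O(M)$, and $Z^O$ has the target stated in the theorem.

On $\mathcal S^O(E)$ put $\zeta'=e^{-\tau}\zeta\in\hat{\mathcal A}'(V)$. It induces a map
$$\operatorname{gr}\zeta':\operatorname{gr}^O_m(E)\to\mathcal A'_{(m)}(V).$$
Since $W_g-1$ and $u_\pm-1$ raise weight, formula (1) and Lemma 4.1 show that $Z^O$ preserves the filtration and that
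$$(\operatorname{gr}Z^O)\circ\Phi=[\pi_*\operatorname{gr}\zeta'].\tag{5}$$

**Lemma 6.2.** The elements $\rho(L)$, for $(+1)$-framed admissible links $L\subset E$, are Zariski dense in $R_V$. The map $\operatorname{gr}\zeta'$ is onto.

*Proof.* Start with any such link. Do surgery on a Y-graph whose leaves are meridians of $T\cup L$, at least one of them a meridian of $L$. If we forget $L$, this leaf is trivial. So the result is again $E$, containing a new $(+1)$-framed admissible link. By Lemma 5.1, $\rho$ changes by the wedge product of the three meridians, with either sign. Thus a translate of a full lattice in $R_V$ is realized.

It follows that the image of $\operatorname{gr}\zeta'$ contains $c(e^\rho)$ for every $\rho\in R_V$. We now *polarize*: put $\rho=\sum s_jt_j$ and take the coefficient of $s_1\cdots s_k$. This shows that the image contains $c(t_1\cdots t_k)$ for all $t_j\in R_V$.

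Given a diagram $D\in\mathcal A'_{(m)}(V)$, cut its $i$-th internal edge and label both ends $y_i$, for each $i$. Every vertex of $D$ meets an internal edge, so the resulting tripods $t_j$ lie in $R_V$. Then $c(t_1\cdots t_k)=D$. ∎

### 6.2. Injectivity for the exterior

**Lemma 6.3** (compare [H]). If $C\subset X$ is a tree clasper with $k+1\ge2$ vertices, then $X_C\in\mathcal S^O(X)$ and $X_C-X\in F^O_k(X)$.

*Proof.* Near each of the $k$ Hopf pairs of leaves, choose a $\pm1$-framed three-component unlink, which we call a block. Blowing down its first component unclasps the two leaves. The other two components are meridians of the leaves, and blowing them down restores the zero framings.

The union of the blocks is admissible in $X$. It remains admissible in $X_C$, because Y-surgery preserves the first homology of a link exterior together with its peripheral classes.

Surgery on any nonempty set of blocks creates a trivial leaf. Deleting the Y-graph of that leaf creates trivial leaves on its neighbours, and so all of $C$ can be deleted. Hence the alternating sum of the surgeries on $X_C$ over all sets of blocks equals $X_C-X$. Telescoping each block one component at a time writes this sum as a sum of brackets of $k$-component admissible links. ∎

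**Lemma 6.4.** Every invariant $f:\mathcal S^O(E)\to\mathbb Q$ of finite O-type extends to an invariant of finite Y-type on $\mathcal C$.

*Proof.* Let $f$ have type $m$. By Lemma 6.3, the sets $\mathcal S^O(X)$ are unions of $Y_{m+2}$-classes, and $f$ is constant on such classes.

Let $\Gamma$ be the image of the submonoid $\mathcal S^O(1)$ in the group $\mathcal C/Y_{m+2}$. Suppose $X\in\mathcal S^O(1)$ and $X'$ represents its inverse. Then $X'$ and $1$ are both related to $X'X$ by admissible surgeries, so $X'\in\mathcal S^O(1)$. Thus $\Gamma$ is a subgroup, and it is finitely generated by (H2). Multiplying by a representative of $E^{-1}$ shows in the same way that the image of $\mathcal S^O(E)$ is the coset $E\Gamma$.

Admissible links in different factors of a product of cylinders have an admissible union. Hence, for $X_i\in\mathcal S^O(1)$,
$$E(X_1-1)\cdots(X_{m+1}-1)\in F^O_{m+1}(E).$$
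So $\gamma\mapsto f(E\gamma)$ is a matrix coefficient of the representation $\mathbb Q\Gamma/I^{m+1}$, where $I$ is the augmentation ideal.

This representation is finite-dimensional and unipotent. It kills torsion, and therefore factors through $z(\Gamma)$. By Malcev's theorem, $f(E\gamma)$ is a polynomial in the coordinates of $z(\gamma)=z(E)^{-1}z(E\gamma)$.

Thus $f$ is the restriction of a polynomial in the coordinates of $z$. These have finite Y-type, and so do their products, by the Leibniz rule for alternating sums. ∎

**Proposition 6.5.** The map $\operatorname{gr}\zeta'$ is an isomorphism.

*Proof.* Let $f$ have O-type $m$ on $\mathcal S^O(E)$. By Lemma 6.4 and the isomorphisms (2), $f$ is a linear function of a finite truncation of $\zeta=e^\tau\zeta'$. So $f=w\circ\zeta'$, where the linear form $w$ on $\mathcal A'(V)$ is supported in finitely many weights.

Suppose that $k$ is the largest weight on which $w$ is nonzero. By Lemma 6.2, $f$ is nonzero on $F^O_k(E)$. Hence $k\le m$.

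Now let $\alpha\in F^O_m(E)$ satisfy $\operatorname{gr}\zeta'(\alpha)=0$. By the above, every invariant of type $m$ kills $\alpha$. Therefore $\alpha\in F^O_{m+1}(E)$. Surjectivity was proved in Lemma 6.2. ∎

### 6.3. The relations in the closed manifold

We now have a surjection
$$\varphi=\Phi\circ(\operatorname{gr}\zeta')^{-1}:\mathcal A'_{(m)}(V)\to\operatorname{gr}^O_m(M).$$
For every $(+1)$-framed admissible link $L\subset E$ it satisfies
$$\varphi\,c(e^{\rho(L)})=[M,L].\tag{6}$$
By (5), $(\operatorname{gr}Z^O)\circ\varphi$ is the natural projection onto $\mathcal B^O_m(H,\mu)$. It remains to prove that $\varphi$ factors through this projection. The case $m=0$ is trivial, so let $m\ge1$.

**Step 1: $\varphi$ factors through $\mathcal A'_{(m)}(H)$.**

Let $v$ be the meridian of any component of $T\cup L$. Do surgery on a Y-graph whose leaves are $y_j$, $v$ and a framed longitude of $T_i$.

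The first leaf is trivial in $E$ once $L$ is forgotten. So we obtain a new admissible link $L'\subset E$, and by Lemma 5.1 we can arrange that
$$\rho(L')=\rho(L)+\delta,\qquad\delta=y_j\wedge v\wedge Qx_i^*.$$
The third leaf is trivial in $M\setminus L$, so $[M,L']=[M,L]$.

By (6) and Zariski density, the polynomial map $\rho\mapsto\varphi c(e^\rho)$ is invariant under translation by $\delta$. A periodic polynomial in one variable is constant, so the derivative in the direction $\delta$ vanishes: $\varphi c(\delta e^\rho)=0$. Polarization gives
$$\varphi c(\delta\,t_1\cdots t_k)=0\qquad(t_1,\dots,t_k\in R_V).$$
Cutting internal edges as in Lemma 6.2, we conclude that $\varphi$ kills every diagram with a label in $\operatorname{im}Q$. Hence $\varphi=\bar\varphi\,\pi_*$ for a map $\bar\varphi$ defined on $\mathcal A'_{(m)}(H)$.

**Step 2: $\bar\varphi$ kills $\partial^\mu_\xi D$.**

Let $\bar\rho(L)\in R_H$ be the image of $\rho(L)$. Let $M^0_L$ be the result of 0-framed surgery on $L\subset M$. Its rational first homology is $H\oplus\mathbb Q^m$. By (Z4) and Lemma 3.3, its cup product form is $\mu+\bar\rho(L)$.

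Let $\xi\in\ker Q$ be integral. Slide $L_1$ over $T_i$ algebraically $\xi(x_i)$ times, for each $i$. The new link $L'$ is isotopic to $L$ in $M$. Since $Q\xi=0$, its components are still null-homologous in $E$. So $L'$ is admissible and $(+1)$-framed in $E$.

The old meridian of $T_i$ links $L_1'$ exactly $\xi(x_i)$ times. Therefore the diffeomorphism $M_L^0\cong M^0_{L'}$ given by the isotopy acts on homology by
$$A_\xi(v)=v+\xi(v)y_1\quad(v\in H),\qquad A_\xi(y_j)=y_j.$$
By naturality of the cup product,
$$\mu+\bar\rho(L')=A_\xi\big(\mu+\bar\rho(L)\big).$$
Since $[M,L']=[M,L]$, equation (6) and Zariski density give
$$\bar\varphi\,c\big(e^{A_{t\xi}(\mu+\rho)-\mu}\big)=\bar\varphi\,c(e^\rho)$$
for all $\rho\in R_H$ and all integers $t$. Both sides are polynomial in $t$, so we may differentiate at $t=0$. Extending $\xi$ by $\xi(y_j)=0$, we obtain
$$\bar\varphi\,c\Big((d_\xi P)[y_1]+(d_\xi\mu)[y_1]\cdot P\Big)=0\tag{7}$$
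for $P=e^\rho$. By polarization, (7) holds for every product $P$ of elements of $R_H$.

Let $D$ be a reduced rooted diagram of weight $m-1$. Label its root $y_1$, and cut its internal edges using the labels $y_2,\dots,y_m$. Because $D$ is reduced, the result $P$ is a product of elements of $R_H$. For this $P$,
$$c\big((d_\xi P)[y_1]\big)=\partial_\xi D,\qquad c\big((d_\xi\mu)[y_1]\cdot P\big)=D\smile d_\xi\mu.$$
So (7) says that $\bar\varphi(\partial^\mu_\xi D)=0$. The integral vectors $\xi$ span $H^*$, which finishes Step 2.

We have obtained a surjection $\mathcal B^O_m(H,\mu)\to\operatorname{gr}^O_m(M)$ whose composite with $\operatorname{gr}Z^O$ is the identity. This proves (O) and completes the proof of the Main Theorem. ∎

## 7. Consequences

In either theory, let $\Gamma_M$ be the group of automorphisms $\alpha$ of $H_1(M;\mathbb Z)$ for which $(M,\alpha)\in\mathcal S(M)$.

**Corollary 7.1.** For unmarked manifolds, the graded spaces are the coinvariants $\mathcal B^O_m(H,\mu)_{\Gamma_M}$ and $\mathcal B^Y_n(H)_{\Gamma_M}$.

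*Proof.* Unmarked manifolds are the $\Gamma_M$-orbits in $\mathcal S(M)$, and the unmarked filtration is the image of the marked one. The Main Theorem gives equivariant isomorphisms $\mathbb Q\mathcal S(M)/F_{m+1}\cong\bigoplus_{k\le m}\mathcal B_k$, compatible as $m$ varies. Take coinvariants. ∎

For homology spheres the two theories are equivalent. The next corollary shows that this fails in general, and that the cup product does affect the answer.

**Corollary 7.2.** Let $b=b_1(M)$. Then
$$\operatorname{gr}^O_1(M)\cong S^2(\Lambda^2H)\big/\big(\Lambda^4H+\langle\omega\cdot\iota_\xi\mu:\ \omega\in\Lambda^2H,\ \xi\in H^*\rangle\big).$$
Its dimension is $b^2(b^2-1)/12$ if $\mu=0$, and it is zero for the 3-torus. If $\mu=0$ and $b\ge3$, no nonconstant invariant of O-type 1 on $\mathcal S^O(M)$ extends to an invariant of any finite Y-type.

*Proof.* The weight-one diagrams are the H-shaped trees. They span $S^2(\Lambda^2H)/\Lambda^4H$, which has dimension $b^2(b^2-1)/12$. A reduced rooted diagram $D$ of weight zero is a single tripod, and $\partial_\xi D=0$ by AS. This gives the formula. For the 3-torus, the contractions $\iota_\xi\mu$ span $\Lambda^2H$.

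Now let $\mu=0$ and $b\ge3$. Then $Z^Y=jZ^O$, where $j:\hat{\mathcal B}^O\to\hat{\mathcal B}^Y$ is induced by inclusion. Take a nonzero H-shaped tree with labels $v_1,v_2$ at one vertex and $v_3,v_4$ at the other. Choose $\xi$ and $v$ with $\xi(v_3)=\xi(v_4)=0$ and $\xi(v)=1$. Up to sign, the tree is $\partial_\xi$ of the product of the tripods $(\text{root},v_1,v_2)$ and $(v,v_3,v_4)$. So $j$ kills $\mathcal B^O_1$.

An invariant of finite Y-type therefore restricts to a linear function of $Z^O$ that vanishes in weight one. If the restriction has O-type 1, it is constant, by the uniqueness in the Main Theorem. ∎

For homology spheres, $\operatorname{gr}^O_m$ vanishes unless $3\mid m$ [GO]. For $b_1=1$, the Conway polynomial shows that it is nonzero for even $m$ [CM]. We obtain nonvanishing for every $m\ge8$.

**Corollary 7.3.** If $b_1(M)=1$, then, with or without markings, we have coefficientwise
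$$\sum_m\dim\operatorname{gr}^O_m(M)\,t^m\ \ge\ \Big(1+\frac{t^9}{(1-t^2)(1-t^6)}\Big)\prod_{j\ge1}\frac1{1-t^{2j}}.$$

*Proof.* Here $\mu=0$, and $\partial_\xi$ lowers the Euler characteristic $\chi$ by one. So $\mathcal B^O$ is also graded by $\chi$. Trees, rooted or not, vanish by AS, so every component of a nonzero diagram has $\chi\le0$.

The part with $\chi=0$ is the polynomial algebra on the even wheels, and no relation meets it. Its Hilbert series is $w(t)=\prod_j(1-t^{2j})^{-1}$.

Connected two-loop diagrams with $2k$ legs have weight $2k+3$ and span a space of dimension $\lfloor k/3\rfloor+1$. Those with an odd number of legs vanish [D]. So the part of $\mathcal A'$ with $\chi=-1$ has series $w(t)\,t^3/((1-t^2)(1-t^6))$.

The relations in this part come from rooted diagrams with $\chi=0$. These are spanned by products of even wheels, one of which is rooted. The series of the relations is therefore at most $w(t)\,t^3/(1-t^2)$. Subtracting gives the bound.

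All the diagrams counted have an even number of legs, and $\Gamma_M$ acts on $H$ by signs. By Corollary 7.1 the bound also holds without markings. ∎
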